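\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}

\begin{document}
\title{Universal planar linkages of optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct, for each $m$ and $V$, a single planar linkage with $O(\sqrt{V\log V})$ bars whose configuration space can be made diffeomorphic to any closed $m$-manifold of bounded geometry and volume at most $V$ by choosing the positions of its pins. For $m\ge3$ this number of bars is optimal up to a constant factor. We also prove an optimal form of the Nash--Tognoli theorem, and show that the number of bars needed to draw an arbitrary Lipschitz curve within $\eps$ is of order $\eps^{-1/2}$.
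\end{abstract}

\section{Introduction}

The subject of this paper is the number of bars that a planar linkage needs in order to have a prescribed configuration space. A \emph{marked linkage} $\cL$ is a finite graph whose edges (the \emph{bars}) have positive lengths, with a list $w_1,\dots,w_s$ of distinguished vertices (the \emph{pins}). For $Z=(z_1,\dots,z_s)\in\C^s$, the \emph{configuration space} $C(\cL,Z)$ is the real algebraic set of maps $\phi$ from the vertices to $\C$ such that
\begin{itemize}
\item $|\phi(v)-\phi(w)|$ is the length of $[vw]$, for every bar $[vw]$;
\item $\phi(w_j)=z_j$ for every $j$.
\end{itemize}

Kapovich and Millson \cite{KM} proved a theorem announced by Thurston: for every closed smooth manifold $M$, some configuration space is a disjoint union of finitely many copies of $M$. Their proof passes through the Nash--Tognoli theorem, and it bounds neither the number of bars nor the number of copies.

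To ask for a bound one has to measure the complexity of $M$. We use the standard measure of quantitative topology, see \cite{CDMW}. For $m\ge1$ and $V\ge2$, let $\cB(m,V)$ be the class of closed smooth $m$-manifolds that admit a Riemannian metric with
$$
|\text{sectional curvature}|\le1,\qquad \text{injectivity radius}\ge1,\qquad \text{volume}\le V .
$$
By rescaling, every closed $m$-manifold lies in one of these classes. We prove

\medskip
\noindent{\bf Theorem A.} {\em For every $m$ there is a constant $C_m$ with the following property. For every $V\ge2$ there is a marked linkage $\cL$ with at most
$$C_m\sqrt{V\log V}$$
bars such that, for every $M\in\cB(m,V)$ and a suitable $Z$, the configuration space $C(\cL,Z)$ is a smooth manifold diffeomorphic to $M$.}

\medskip
Thus the graph and the lengths of the bars do not depend on $M$. Also, $M$ appears exactly once, as asked for in \cite[Chapter 1, Question 3]{Ko}. The number of bars cannot be lowered, even if one gives up both of these features.

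\medskip
\noindent{\bf Theorem B.} {\em For every $m\ge3$ there is $c_m>0$ such that, for all large $V$, some connected $M\in\cB(m,V)$ is not homotopy equivalent to any component of any configuration space of a linkage with at most $c_m\sqrt{V\log V}$ bars.}

\medskip
The proofs determine how much topology $n$ bars can carry.

\medskip
\noindent{\bf Corollary C.} {\em Fix $m\ge3$. The number of homotopy types of closed connected $m$-manifolds that are configuration spaces of linkages with at most $n$ bars is $2^{\Theta(n^2)}$ as $n\to\infty$.}

\medskip
Most of the work goes into an optimal form of the Nash--Tognoli theorem \cite{N,T}. A \emph{circuit} is a finite sequence of \emph{gates}, each of which is an input variable, a real constant, or the sum or product of two earlier gates. Some gates are declared outputs, so a circuit computes a polynomial map.

\medskip
\noindent{\bf Theorem D.} {\em For every $m$ and $V$ there are a product of $O_m(\log V)$ round spheres of dimension $O_m(1)$, and a circuit on it with $O_m(\sqrt{V\log V})$ gates, with the following property. For every $M\in\cB(m,V)$ the constants of the circuit can be chosen so that its zero set is a nonsingular real algebraic set diffeomorphic to $M$.}

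\medskip
For $m\ge3$ this bound is also optimal, by Theorem B and Proposition \ref{transition}. Finally, we find the size of the linkage that ``signs your name''.

\medskip
\noindent{\bf Theorem E.} {\em For $0<\eps<1/2$ there is a marked linkage $\cL$ with $O(\eps^{-1/2})$ bars and a vertex $P$ with the following property. For every $1$-Lipschitz map $\gamma$ from $\R/2\pi\Z$ to the unit disk there are $Z$ and a diffeomorphism $\theta\mapsto\phi_\theta$ from $\R/2\pi\Z$ onto $C(\cL,Z)$ such that $|\phi_\theta(P)-\gamma(\theta)|\le\eps$ for all $\theta$.

Conversely, there is $c>0$ such that, for small $\eps$, the image of some such $\gamma$ is not within Hausdorff distance $\eps$ of the set of positions of any vertex of any linkage with at most $c\,\eps^{-1/2}$ bars.}

\begin{rem}
One can dispense with pins by tying each of them with three bars to a rigid triangle. The lengths then depend on $M$. The space of realizations is $M$ modulo all isometries, and $M\sqcup M$ modulo orientation-preserving ones. As observed in \cite{KM}, the reflection symmetry in general rules out a single copy in the second convention.
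\end{rem}

\begin{rem}
Our lower bounds concern the worst manifold or curve in the class. Our linkages use exact lengths and exact pin positions, and we make no claim about stability under perturbation or about scheme structures.
\end{rem}

The earlier bounds on the size of linkages that we know are in terms of the degree of a given algebraic curve; see \S\ref{history}. There are three obstacles to obtaining Theorem A along the classical lines.

(a) A manifold in $\cB(m,V)$ can have Betti numbers of order $V$, so we cannot afford a bar, or a coefficient of a polynomial, for each chart. Instead we describe $M$ by a table of $O(V\log V)$ bits (\S\ref{finite}). We store the table in $O(\sqrt{V\log V})$ real constants, and a polynomial consults it a bounded number of times (\S\ref{approx}).

(b) Tognoli's removal of unwanted components needs a cobordism from $M$ to a standard manifold. To tabulate it we would need its volume to be $O(V)$. This is a conjecture of Gromov, and the bounds in \cite{CDMW} are superlinear. We construct instead a cobordism with $O(V^2)$ charts, each of which can be recovered from boundedly many entries of tables of the allowed size (\S\ref{cob}).

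(c) The classical elementary linkages have several realizations over each input. We replace them by linkages that have only one (\S\ref{elementary}).

\tableofcontents

\section{Some polynomial approximation}\label{approx}

\begin{conv}
We work with \emph{families} of objects. Each member of a family carries a parameter $V\ge2$, and only finitely many members have the same $V$. Except in the proofs of the lower bounds, we put
$$n=\lceil\sqrt{V\log_2V}\,\rceil\ge2 .$$
The constants in $O(\cdot)$ depend only on the family and on any subscripts. An object is \emph{fixed} if it takes only finitely many values on the whole family. A family of polynomial maps has \emph{cost} $O(n)$ if all members with the same $V$ are computed by one circuit with $O(n)$ gates, in which only the values of the constants depend on the member. Note that every power of $\log V$ is $O(\sqrt n)$.
\end{conv}

\begin{defn}
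A family of maps $f:\{0,1\}^b\to\{0,1\}^{b'}$ is \emph{quick} if it is a composition of $O(1)$ \emph{steps}. Each step maps words of length $O(\log V)$ to words of length $O(\log V)$ and is of one of two kinds:
\begin{itemize}
\item a map computed by a Boolean circuit with $O(n)$ gates;
\item a \emph{look-up}, which appends to the word the value of an arbitrary function (the \emph{table}) of its first $\log_2V+O(1)$ letters (the \emph{address}).
\end{itemize}
The tables may depend on the member. Everything else depends only on $V$.
\end{defn}

Let $S(t)=3t^2-2t^3$. This map preserves $[0,1]$, and on that interval
$$S(1-t)=1-S(t),\qquad 3S(t)\le(3t)^2,\qquad 0\le S'(t)\le\min(6t,3/2).$$
Hence for $p\ge1$ the iterate $S_p$ of $S$ of a suitable order $\log_2(pn)+O(1)$ satisfies
\begin{equation}\label{sharp}
S_p\le2^{-pn}\ \text{ and }\ S_p'\le2^{-pn}\ \text{ on }[0,1/4],\qquad S_p'=O(pn)\ \text{ on }[0,1].
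\end{equation}
The symmetric estimates hold on $[3/4,1]$.

\begin{lem}\label{memory}
Let $f$ be quick and let $A>0$. There is a polynomial map $F:[0,1]^b\to[0,1]^{b'}$ of cost $O_A(n)$ such that:

(1) the first partial derivatives of $F$ are $O_A(n)$ on the cube;

(2) if $a\in\{0,1\}^b$ and $|t-a|_\infty\le1/16$, then the components of $F(t)-f(a)$ and the first partial derivatives of $F$ at $t$ have absolute value at most $2^{-An}$.
\end{lem}

\begin{proof}
We first represent each step by a polynomial map between unit cubes which has cost $O(n)$, is correct within $1/8$ at the vertices, and has all its gates $O(1)$ on the cube. The last property implies, by induction on the gates, that its partial derivatives are $2^{O(n)}$.

For a Boolean circuit, replace negation by $1-t$ and conjunction by $tt'$.

A table has $O(n^2)$ letters in all. Split the address into two words $\alpha,\alpha'$ so that $\alpha$ takes $O(n)$ values, and so that for each $\alpha$ the entries, written one after another, form a word $x_\alpha$ of length $O(n)$. Let $e_\alpha(t)$ be the product of factors $t_j$, $1-t_j$ that equals $1$ at $\alpha$ and $0$ at the other words of that length. On the cube these polynomials are nonnegative and have sum $1$. Together they have cost $O(n)$. Define $e_{\alpha'}$ in the same way.

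Let $g$ be the third iterate of $4t(1-t)$. It preserves $[0,1]$ and maps each of $[0,1/8]$ and $[7/8,1]$ onto $[0,1]$. So there is $c_\alpha\in[0,1]$ such that $g^k(c_\alpha)$ is within $1/8$ of the $k$-th letter of $x_\alpha$, for every position $k$. Compute
$$c(t)=\sum_\alpha c_\alpha e_\alpha(t)\in[0,1]$$
and its first $O(n)$ iterates under $g$. Represent the $l$-th letter of the entry by $\sum_{\alpha'}e_{\alpha'}(t)\,g^{k(\alpha',l)}(c(t))$, where $k(\alpha',l)$ is the position of this letter in $x_\alpha$. This has the required properties.

Now compose the steps, applying $S_p$ to every coordinate at the beginning, between the steps and at the end. Call the result $F_0$. It has cost $O_p(n)$, and its partial derivatives are at most $(pn)^C2^{Cn}$ with $C$ independent of $p$. Suppose that $|t-a|_\infty\le1/4$. If $p$ is large, then inductively each step receives its input with error at most $2^{-pn}$ and returns its output with error at most $1/4$. So $F_0(t)$ is within $2^{-pn}$ of $f(a)$. By \eqref{sharp}, applied to the first $S_p$, the derivatives at such $t$ are at most $(pn)^C2^{(C-p)n}$.

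Finally, choose $p$ large and then $p'$ much larger, and put
$$F(t)=F_0(t)\prod_{j=1}^bS_{p'}\big((2t_j-1)^2\big).$$
The product takes values in $[0,1]$ and has partial derivatives $O(p'n)$. It is at most $2^{-p'n}$ if some $t_j$ lies in $[1/4,3/4]$, and elsewhere the derivatives of $F_0$ are small. This gives (1). Within $1/16$ of a vertex we have $(2t_j-1)^2>3/4$ for all $j$, so \eqref{sharp} gives (2).
\end{proof}

Let $\T$ be the unit circle and let $T$ be a fixed compact nonsingular real algebraic set. Put $E=T\times\T^r$, where $r=O(\log V)$ depends only on $V$. We write points of $E$ as $(y,z)$, where the $z_j\in\R/2\pi\Z$ are angles. A polynomial on $E$ is a polynomial in $y$, $\cos z_j$, $\sin z_j$. We write $\|\cdot\|_1$ for the $C^1$ norm.

\begin{defn}
A family of smooth maps $\Phi$ on $E$, with $O(\log V)$ real components, is \emph{cheap} if the components are $O(1)$, if $\|\Phi\|_1\le n^{O(1)}$, and if for every $A$ there is a polynomial map $\tilde\Phi$ of cost $O_A(n)$ with $\|\Phi-\tilde\Phi\|_1\le n^{-A}$.
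\end{defn}

For a word $a$, let $\langle a\rangle$ be the vector with coordinates $(2a_j-1)\pi/2$.

\begin{lem}\label{cheap}
(1) A cheap map remains cheap if we append $O(\log V)$ components, each of which is a fixed smooth function of $O(1)$ old components, or a product of distinct old components with values in $[0,1]$. Here the choice of the old components must depend only on $V$.

(2) Let $f$ be a quick map on $\{0,1\}^b$, and let $z'$ be a block of $b$ of the angles. There is a cheap map that equals $f(a)$ wherever $|z'-\langle a\rangle|_\infty\le2/5$.
\end{lem}

\begin{proof}
(1) By Jackson's theorem, a smooth function of $d$ variables can be approximated on a given cube, within $n^{-A}$ in $C^1$, by a polynomial of degree $O_A(n^{1/2d})$. Such a polynomial has cost $O_A(\sqrt n)$. Substitute into it the approximations of the old components. By the chain rule the $C^1$ error is at most $n^{O(1)-A}$, and $A$ is arbitrary. The same estimate holds for products, which together have cost $O(\log^2V)$.

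(2) Let $\beta:\T\to[0,1]$ be smooth, equal to $1$ within $2/5$ of $\pm\pi/2$, and equal to $0$ at distance at least $1/2$ from these points. Put $\bar\beta=\prod\beta(z'_j)$ and $\Phi=\bar\beta f(a)$, where $\langle a\rangle$ is nearest to $z'$. Evaluate the map $F$ of Lemma \ref{memory} at $t_j=(1+\sin z_j')/2$. Since $\cos(1/2)>7/8$, part (2) of that lemma applies on the support of $\bar\beta$. Therefore $\|\Phi-\bar\beta F\|_1\le n^{O(1)}2^{-An}$. By part (1) of that lemma, we may now replace the cheap function $\bar\beta$ by a sufficiently accurate polynomial approximation.
\end{proof}

\section{Elementary linkages}\label{elementary}

\subsection{Linear systems}

A \emph{system} is a finite set of equations
$$\sum_ja_ju_j=b,\qquad a_j\in\R,\quad b\in\C,$$
in unknowns $u_j\in\T\subset\C$.

\begin{lem}\label{linear}
Consider a system with $O(n)$ unknowns and $O(n)$ equations, each having $O(1)$ terms. Its solution set is linearly isomorphic to a configuration space $C(\cL,Z)$, where $\cL$ has $O(n)$ bars and does not depend on the right-hand sides. We may also require a vertex at any given position $\sum a_ju_j+b$ with $O(1)$ terms.
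\end{lem}

\begin{proof}
Pin a vertex at $0$ and join it by unit bars to vertices $u_j$. We use two constructions. Each determines its new vertices uniquely and puts no constraint on the old ones.

(i) Given a bar $[AB]$ and a real $t\ne0,1$, a degenerate triangle on $[AB]$ gives a vertex at $A+t(B-A)$. Using $t=2$ and then $t=1/2$ also gives a new vertex at $B$.

(ii) Given bars $[AB]$ and $[AD]$, add a vertex $C$ with bars $[DC]$ and $[BC]$ of lengths $|AB|$ and $|AD|$. Join the midpoints of $[AB]$ and $[DC]$ by a bar of length $|AD|$. Then $D-A$, $C-B$ and their average have the same norm, so $C=B+D-A$. This is the rigidified parallelogram of \cite{KM}.

By (i) we get bars from $0$ to $a_ju_j$, and by (ii) we can translate a bar along a path of bars. So $O(1)$ bars give a new vertex at $\sum a_ju_j$, which we pin at $b$. For the last assertion, treat $b$ as a real multiple of a pinned unknown.
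\end{proof}

A map between real algebraic sets is \emph{regular} if it is given by rational functions whose denominators do not vanish on the source. An \emph{isomorphism} is a regular map with a regular inverse.

\begin{defn}
Let $f:\T^k\to\T$ be regular and let $J\subsetneq\T^k$ be an algebraic subset. A system with $k$ unknowns marked as inputs and one marked as output \emph{computes $f$ off $J$} if:

(1) some regular map assigns to every $x\in\T^k$ a solution with input $x$ and output $f(x)$;

(2) for $x\notin J$ there is no other solution with input $x$.

\noindent We then call $f$ \emph{computable}. The system is \emph{reliable} if every solution with input $x$ has output $f(x)$, even when $x\in J$.
\end{defn}

Suppose that $f_1,\dots,f_l$ are computable, that $g$ is computed off $J$, and that the image of $(f_1,\dots,f_l)$ is not contained in $J$. Identifying outputs with inputs shows that $g(f_1,\dots,f_l)$ is computable. A function $\sum a_jf_j+b$ with real $a_j$ is also computable, provided that it takes values in $\T$.

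\subsection{The rotator}

For $0<|a|<1$ let $B_a(u)=(u-a)/(1-\bar au)$.

\begin{lem}\label{rotator}
For real $a$, the map $B_a$ is computable. For every $\mu\in\T$, some reliable system computes $u\mapsto\mu u$ off a set that does not contain $1$.
\end{lem}

\begin{proof}
For $u\in\T$ and any complex $a$ with $0<|a|<1$, the circle $|v-u+a|=|a|$ meets $\T$ in $u$ and in the mirror image of $u$ in the line $\R(u-a)$. This mirror image is $B_a(u)$. The two points are the parallelogram and antiparallelogram positions of a quadrilateral.

Now let $a$ be real, and put
$$a_1=a,\qquad a_2=ia,\qquad a_3=B_{a_2}(B_{a_1}(0))=-\frac{a(1+i)}{1-ia^2},\qquad\lambda=\frac{1+ia^2}{1-ia^2}\notin\R .$$
The map $B_{a_3}\circ B_{a_2}\circ B_{a_1}$ fixes $0$ and has derivative $\lambda$ there, so it is the rotation by $\lambda$. Since $|a_3|>|a|$, no two of the $a_j$ are opposite. Hence no composition of one or two of the three maps fixes $0$. Consider the system
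$$u_j-u_{j-1}-|a_j|w_j=-a_j\quad(j=1,2,3),\qquad u_0+u_3-|1+\lambda|\,w=0 .$$
It says that
$$u_j\in\{u_{j-1},\,B_{a_j}(u_{j-1})\},\qquad u_3\in\{\lambda u_0,\,\bar\lambda u_0\},$$
and it determines $w_j$ and $w$. There are sixteen choices. All but one of them equate the values at $u_0$ of two different M\"obius maps, which is possible for at most two values of $u_0$. So, off a finite set, the system computes both $u_1=B_a(u_0)$ and $u_3=\lambda u_0$.

Since $\mu$ is a real combination of $1$ and $\lambda$, some system computes $\mu u$ off a finite set $J$. Multiplying its right-hand sides by $\kappa\in\T$ multiplies its solutions by $\kappa$, so the new system computes $\mu u$ off $\kappa J$. Take two such systems whose exceptional sets are disjoint and avoid $1$. Identify their inputs, and identify their outputs.
\end{proof}

It follows that complex coefficients are allowed in linear combinations of computable functions.

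\subsection{The multiplier}

\begin{lem}\label{multiplier}
Some reliable system computes $(z,v)\mapsto zv$ off a set that does not contain $(1,1)$.
\end{lem}

\begin{proof}
Let $a=1/2$. The product $B_a(v)B_{-a}(v)$ equals $B_{a^2}(v^2)$. By partial fractions it is a linear combination of $1$, $B_a(v)$, $B_{-a}(v)$. Composing it with $B_{-a^2}$, we see that $v^2$ is computable.

Take a system that computes $v^2$ off $J_1$, and one that computes $iz$ off $J_2$. In the first, replace each right-hand side $b$ by $bz$, written as a real combination of $z$ and $iz$. This multiplies its solutions by $z$. So we have computed $z(v/z)^2=v^2/z$ off the set where $v/z\in J_1$ or $z\in J_2$. Consequently $g(v)^2/z$ is computable for every computable $g:\T\to\T$.

Write $B=B_a(v)$. The identity $avB=B-v+a$, and its product with $v$, show that $vB$ and $v^2B$ are computable. Furthermore,
$$B^2-2a^2(vB)^2+a^4(v^2B)^2=a^2(v^2-1)^2+(1-a^2)^2v^2+2a(1-a^2)(v^3-v).$$
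Thus $v^3-v$ is a linear combination of squares of computable functions. Replacing $v$ by $iv$ gives the same for $v^3+v$, and hence for $v$. Dividing by $z$, we find that $v/z$ is computable. So are $1/z=(v/z)/v$ and $zv=v/(1/z)$ as functions on $\T^2$, since the substitutions used are bijections of $\T^2$.

Suppose that $zv$ is computed off $J$. As $J$ is closed and nowhere dense, compactness gives finitely many points $(\mu,\nu)\notin J$ such that every $(z,v)$ satisfies $(\mu z,\nu v)\notin J$ for at least one of them. Take unknowns $z,v,w$. For each of these points, form $\mu z$, $\nu v$, $\mu\nu w$ by Lemma \ref{rotator}, and make them the inputs and the output of a copy of our system. In any solution at least one copy forces $w=zv$. The solution is unique off an algebraic set that does not contain $(1,1)$.
\end{proof}

\subsection{Transition from circuits to linkages}

\begin{prop}\label{transition}
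Let $F$ be a family of polynomial maps of cost $O(n)$ on a product, depending only on $V$, of $O(n)$ fixed round spheres. For each $V$ there is a marked linkage $\cL$ with $O(n)$ bars such that, for each member, $F^{-1}(0)$ is isomorphic to $C(\cL,Z)$ for some $Z$.

Given $\eta>0$ and two gates $x,y$, we can arrange that some vertex is always within $\eta$ of $x+iy$.
\end{prop}

\begin{proof}
We want to let all variables range over $\RP^1$ without creating solutions at infinity. Embed a sphere $\sum x_j^2=R^2$ in a power of $\RP^1$ by the coordinates $x_j$ and the ratios $x_j/(x_k+2R)$. We claim that the image is the set of all real points of the closure of the image of the complex quadric. Indeed, suppose that a real point is the limit of the images of a sequence of complex points. If the sequence is bounded, it converges to a point of the real sphere. Otherwise pass to a subsequence on which one coordinate $x_k$ has the largest modulus and tends to $\infty$. The ratios $x_j/(x_k+2R)$ then have finite limits $t_j$, with $t_k=1$ and $\sum t_j^2=0$. These cannot all be real, and the claim follows. So the image is defined by fixed multihomogeneous equations.

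Add a variable for each gate, together with its defining equation, with denominators cleared. Set the outputs equal to $0$. By induction on the gates, in every solution each variable is finite and has its intended value. Thus the solution set is isomorphic to $F^{-1}(0)$.

Identify $\RP^1$ with $\T$ by $u=(1+i\delta x)/(1-i\delta x)$, where $\delta>0$. Each equation becomes a complex polynomial equation of bounded degree in $O(1)$ of the unknowns $u$. Only the equations $u=b$ that come from constant gates depend on the member. Introduce unknowns for the monomials by Lemma \ref{multiplier}, and for their products with $i$ by Lemma \ref{rotator}. We obtain a system as in Lemma \ref{linear}.

By reliability, every solution of this system lies over a point of $F^{-1}(0)$. Choose $\delta$ so small that, for the finitely many members with the given $V$, all the monomials stay close to $1$. Then all exceptional sets are avoided. So over each point of $F^{-1}(0)$ there is exactly one solution, and it is a regular function of the point.

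For the last assertion, note that $(u-1)/(2i\delta)=x/(1-i\delta x)$ tends to $x$ uniformly as $\delta\to0$, and use the last assertion of Lemma \ref{linear}.
\end{proof}

\section{Manifolds of finite type}\label{finite}

\begin{defn}
An \emph{atlas} on a compact manifold $X$, possibly with boundary, consists of:
\begin{itemize}
\item finitely many open embeddings $\varphi_i:U_i\to X$, $i\in I$, of arbitrary manifolds $U_i$, which may be empty and which we identify with their images;
\item compact sets $K_i\subset U_i$ whose interiors cover $X$;
\item a reflexive symmetric relation $i\sim j$ (being \emph{neighbors}) that holds whenever $U_i$ meets $U_j$;
\item \emph{colors} $c(i)$, which differ for distinct neighbors.
\end{itemize}
A family of atlases has \emph{finite type} if there are $O(1)$ colors, each index has $O(1)$ neighbors, and the pairs $(U_i,K_i)$ and the transition maps $\varphi_j^{-1}\varphi_i$, with their domains, all come from one finite list. A map $f$ from $X$ to a fixed manifold has \emph{finite type} if the maps $f\varphi_i$ all come from one finite list.
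\end{defn}

Entries of these lists are coded by $O(1)$ bits. The \emph{record} of $i$ consists of its color, its neighbors, and the codes of $(U_i,K_i)$ and of the transition maps to the neighbors.

\begin{defn}
An atlas of finite type is \emph{succinct} if $I\subset\{0,1\}^b$ with $b=O(\log V)$, and the record is a quick function of $i$. Words outside $I$ are given a null record. A map $f$ of finite type is \emph{succinct} if the code of $f\varphi_i$ is a quick function of $i$.
\end{defn}

We will use two observations constantly.

\smallskip
\noindent{\bf Tabulation.} If there are $O(V)$ charts, then after renumbering them everything of finite type is succinct, since one table holds all the records.

\smallskip
\noindent{\bf Locality.} Suppose that the restriction of an object to the chart $i$ is determined by the codes and the neighbor relation within bounded distance of $i$, together with the order relations among the indices found there. If the given data are succinct, so is the object. Indeed, only finitely many cases occur, and $O(1)$ evaluations of quick maps and comparisons of indices decide among them.

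\smallskip
For example, choose once and for all, for each $(U,K)$ in the list, an embedding $e$ of $U$ in a Euclidean space, a compactly supported smooth $\chi:U\to[0,1]$ equal to $1$ near $K$, and a smooth function $\ge0$ that is positive exactly on the interior of $K$. Normalizing the last functions gives a partition of unity $\psi_i$ with supports in $K_i$. Put
\begin{equation}\label{whitney}
\iota_i=\chi_i\cdot(1,e_i),\qquad \iota=\Big(\sum_{c(i)=c}\iota_i\Big)_{c}\,,
\end{equation}
where $c$ runs over the colors. Charts of the same color are disjoint. So $\iota$ is an immersion into a fixed Euclidean space, and it embeds each set $\{\chi_i>0\}$. By locality, it is succinct if the atlas is.

\begin{lem}\label{rounding}
The diffeomorphism types in the classes $\cB(m,V)$ are represented by a family of manifolds with atlases of finite type having $O(V)$ charts.
\end{lem}

\begin{proof}
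By \cite{BMR} we may change the metric by a bounded factor so that all covariant derivatives of the curvature are bounded in terms of $m$ and the order. The injectivity radius stays bounded below \cite{CGT}. Take normal coordinates at the points of a maximal separated set. This gives $O(V)$ balls, each meeting $O(1)$ others, such that the concentric balls of half the radius cover $M$, and the derivatives of each order of the transition maps are uniformly bounded. Color the balls greedily. Formula \eqref{whitney} then gives an immersion $\iota:M\to\R^k$, with $k$ fixed, whose derivatives of each order are bounded and whose differential is bounded below.

For a fixed small $\rho$, the map $(x,v)\mapsto\iota(x)+v$ is a local diffeomorphism on the bundle $N$ of normal vectors of length less than $\rho$. Give $N$ the induced flat metric, which has volume $O(V)$. The function $|v|$ is $1$-Lipschitz, and its sublevel sets below $\rho$ are compact. So a convex set of diameter less than $\rho/2$ lifts uniquely to $N$ through any point above it with $|v|\le\rho/2$. Two such lifts that meet agree over the whole intersection of the convex sets.

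Let $\nu(x)$ be the orthogonal projection onto the normal space. The map $F(x,v)=(\nu(x),v)$ takes values in the manifold $\mathcal E$ of pairs $(P,v)$, where $P$ is an orthogonal projection of rank $k-m$ and $Pv=v$. Its $C^2$ norm in flat coordinates is bounded.

Fix a small $\delta$. There are $O(V)$ points $p\in N$ over $\delta\Z^k$ with $|v|\le\rho/2$. At each of them, take the first-order Taylor polynomial of $F$ and round its coefficients to multiples of $\delta^2$. Combine these polynomials by lifting a standard $\delta\Z^k$-invariant partition of unity, supported in cubes of side $2\delta$. Then retract onto $\mathcal E$. On $\{|v|\le\rho/4\}$ we obtain a map $F'=(P',v')$ within $C\delta$ of $F$ in $C^1$, with $C$ independent of $\delta$. On each lifted open cube $C_p$ of side $4\delta$, centered at $p$ and lying in this region, $F'$ belongs to a finite list when written in coordinates centered at $p$.

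Let $M'=\{v'=0\}$. Since $P'$ is close to $\nu(x)$, this equation is equivalent to $\nu(x)v'=0$. On each normal disk the map $v\mapsto\nu(x)v'$ is $C^1$-close to the identity. So it has exactly one zero, which is nondegenerate and close to the center. Hence $M'$ is the graph of a smooth section over $M$.

Take the nonempty sets $M'\cap C_p$ as charts, and their intersections with the concentric closed cubes of side $2\delta$ as compact sets. Call two charts neighbors if their cubes meet, and color them greedily. The transition maps are restrictions of translations, and they come from a finite list. In particular, only finitely many diffeomorphism types occur for each $V$.
\end{proof}

\section{Succinct cobordisms}\label{cob}

Let $M$ and $M'$ be families of closed manifolds with succinct atlases. A \emph{succinct cobordism} between them is a family $W$, with $\partial W=M\sqcup M'$, carrying a succinct atlas that is compatible with the given ones. Compatibility means that the union of the given atlases with the atlas induced on $\partial W$ can be made succinct by extending the neighbor relation. In forming unions we always use separate colors.

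\begin{lem}\label{gluing}
Succinct cobordisms can be composed. The double $X$ of a succinct cobordism $W$ has a succinct atlas in which the charts meeting $\partial W$ are the products of the given boundary charts with a fixed interval $(-\eps,\eps)$. There is a succinct function $h$ on $X$ that equals the coordinate $t$ of this interval for $|t|\le\eps/2$, and satisfies $|h|\ge\eps/2$ elsewhere.
\end{lem}

\begin{proof}
For each entry of the list, choose a vector field that points inward along the boundary, and combine these fields using the $\psi_i$. In charts, the resulting field comes from a finite list. So for a fixed $\eps$, the trajectories from $K_i\cap\partial W$ stay in $U_i$ up to time $\eps$. They define a collar, and locality applies to it, since each trajectory stays in one chart.

Glue two cobordisms along $M'$ by these collars. Take the charts $U_i'\times(-\eps,\eps)$, with compact sets $K_i'\times[-3\eps/4,3\eps/4]$, where $(U_i',K_i')$ are the charts of $M'$. Keep the old charts, deleting $M'$ from each $U_j$ and the collar $M'\times[0,\eps/2)$ from each $K_j$. The collar chart $i$ can meet $U_j$ only if $i$ and $j$ have a common neighbor. By locality, the new atlas is succinct. The double is treated in the same way. For $h$, take an odd nondecreasing function of $t$ that is locally constant for $|t|\ge3\eps/4$, and extend it by constants.
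\end{proof}

\begin{thm}\label{cobordism}
Let $M$ be a family of closed $m$-manifolds with atlases of finite type having $O(V)$ charts. Then $M$ is succinctly cobordant to a fixed manifold $Y$, equipped with the atlas consisting of one chart.
\end{thm}

\begin{proof}
We use induction on $m$. If $m=0$, join the points in pairs by intervals. If one point is left over, join it to a single point $Y$. This cobordism is succinct by tabulation.

Let $m\ge1$. By tabulation we may recolor so that distinct indices with a common neighbor have different colors.

\medskip
\noindent{\bf Step 1. The space of pairs.} Let $\tilde H$ be the spherical blow-up of $M\times M$ along the diagonal. It is a compact manifold whose boundary is the sphere bundle of $TM$. The exchange of factors acts freely on it. Let $H$ be the quotient, so that $\partial H=\mathbb P(TM)$.

For an unordered pair $\{i,j\}$, with $i=j$ allowed, let $H_{ij}$ be the image in $H$ of the part of $\tilde H$ over $U_i\times U_j$. Define its compact set in the same way from $K_i\times K_j$. Call $\{i,j\}$ and $\{k,l\}$ neighbors if $i\sim k$ and $j\sim l$, or if $i\sim l$ and $j\sim k$. These charts and their transition maps are determined by the transition maps among the indices involved.

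We also need colors. Order the old colors, and write each pair as $(i,j)$ with $c(i)\le c(j)$. Give it the color $(c(i),c(j),\tau)$. Here $\tau=\sgn(i-k)$ if $c(i)<c(j)$ and $j$ has a neighbor $k$ of color $c(i)$, which is then unique. In all other cases $\tau=0$. Suppose that the neighbors $(i,j)$ and $(k,l)$ have the same color. If $i\sim k$ and $j\sim l$, they are equal. So assume that $i\sim l$ and $j\sim k$. If $c(i)=c(j)$, then $i=l$ and $j=k$. If $c(i)<c(j)$, then $\sgn(i-k)=\sgn(k-i)$, so $i=k$. Then $j$ and $l$ are neighbors of $i$ of the same color, so $j=l$. Thus $H$ has a succinct atlas.

\medskip
\noindent{\bf Step 2. A map to projective space.} With the notation of \eqref{whitney}, put
$$d(x,y)^2=\sum_{i}|\iota_i(x)-\iota_i(y)|^2,\qquad o_c(x,y)=\sum_{c(i)=c(j)=c}\sgn(i-j)\,\chi_i(x)\chi_j(y).$$
The map $(\iota_i)_{i\in I}$ is an embedding, so $d$ is a smooth defining function for $\partial\tilde H$. Hence
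$$\Big(\frac{\iota(x)-\iota(y)}{d(x,y)},\ \big(o_c(x,y)\big)_c\Big)$$
extends to a smooth map from $\tilde H$ to a fixed space $\R^k$, which is odd under the exchange. At a boundary point, represented by a tangent vector $v$, its value is a nonzero multiple of $(d\iota(v),0)$.

This map does not vanish in the interior either. Suppose that $x\ne y$, $\iota(x)=\iota(y)$ and $x\in K_i$. Then $\chi_j(y)=1$ for some $j$ of the same color as $i$. We have $j\ne i$, because $\iota$ embeds $\{\chi_i>0\}$. So $o_{c(i)}(x,y)=\pm1$.

We obtain a map $f:H\to\RP^{k-1}$ that extends the projectivization of $d\iota$. It is succinct by locality.

\medskip
\noindent{\bf Step 3. A fixed cobordism.} Let $G$ be the Grassmannian of $m$-planes in $\R^k$, and let $\Lambda\subset\R^k$ be a subspace of codimension $m-1$. Let $\Sigma$ be the manifold of pairs $(\Pi,l)$, where $\Pi\in G$ and $l$ is a line in $\Pi\cap\Lambda$. It has the same dimension as $G$. A generic $\Pi$ has one preimage, so $\Sigma\to G$ has degree $1$ modulo $2$.

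We use Thom's theorem in the form given in \cite[\S17]{CF}. There are maps of closed manifolds $\Sigma_j\to G$ that represent a basis of $H_*(G;\Z/2)$, and any such maps form a basis of the unoriented bordism of $G$ over the unoriented cobordism ring. Take $\Sigma_0=G$. Then the other $\Sigma_j$ have smaller dimension, and the coefficient of $[\Sigma_0]$ in $[\Sigma]$ is $1$. So there is a smooth map of a compact manifold $\Omega\to G$ with
$$\partial\Omega=\Sigma\ \sqcup\ G\ \sqcup\ \bigsqcup_{j\ge1}Y_j\times\Sigma_j,\qquad\dim Y_j>0 .$$

\medskip
\noindent{\bf Step 4. Reduction of dimension.} Let $M\to G$ be the Gauss map of $\iota$. In charts, only finitely many maps occur for it and for $f$. The group $O(k)$ is transitive on $G$ and on $\RP^{k-1}$. By Sard's theorem we can therefore apply one rotation to all the data of Step 3 so that the following hold for the whole family. The maps $f$ and $f|\partial H$ are transverse to $\mathbb P(\Lambda)$, and the Gauss map is transverse to $\Omega$, to $\partial\Omega$ and to every $\Sigma_j$.

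Put $M_j=M\times_G\Sigma_j$. Then
$$\partial\big(f^{-1}\mathbb P(\Lambda)\big)=M\times_G\Sigma,\qquad
\partial(M\times_G\Omega)=(M\times_G\Sigma)\ \sqcup\ M\ \sqcup\ \bigsqcup_{j\ge1}Y_j\times M_j .$$
Give $f^{-1}\mathbb P(\Lambda)$ the charts cut out by the $H_{ij}$. Give each fiber product the preimages of the $U_i$ as charts. These atlases are succinct. They are compatible along $M\times_G\Sigma$ by locality, since $H_{ij}$ meets $\partial H$ only if $i\sim j$. By Lemma \ref{gluing}, $M$ is succinctly cobordant to $\bigsqcup Y_j\times M_j$.

Each nonempty $M_j$ has dimension $m-\dim Y_j<m$, and has an atlas of finite type with $O(V)$ charts. Apply the induction hypothesis to $M_j$, multiply the resulting cobordism by $Y_j$, and compose. The boundedly many charts on the far end can be merged into one.
\end{proof}

\section{Realization of smooth manifolds}\label{realization}

In this section we prove Theorem D and deduce Theorem A.

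Take the family $M$ of Lemma \ref{rounding} and the cobordism $W$ of Theorem \ref{cobordism}. By adding a disk to $W$, we may assume that $Y$ is nonempty. Every closed manifold is diffeomorphic to a nonsingular real algebraic subset of a Euclidean space that is \emph{projectively closed}, that is, Zariski closed in the ambient real projective space \cite[Corollaries 2.5.14 and 2.8.6]{AK}. Identify each of the finitely many values of $Y$ with such a set.

Let $X$ be the double of $W$, and let $h$ be the function of Lemma \ref{gluing}. Thus $h^{-1}(0)=M\sqcup Y$. Define $\iota:X\to\R^k$ by \eqref{whitney}, using the inclusion as the embedding $e$ of the chart $Y\times(-\eps,\eps)$. On a fixed neighborhood of $Y$, the cutoff of this chart is $1$ and all the other cutoffs vanish. There $\iota$ is the restriction of an affine embedding.

\subsection{Equations for $X$}

Let $G$ now be the set of orthogonal projections of $\R^k$ of rank $k-m-1$. Let $\nu:X\to G$ be the normal Gauss map, and put $T=\RP^k\times G$. We realize $\RP^k\supset\R^k$ by projections as well. Then $T$ is a fixed nonsingular algebraic subset of a product of two round spheres. Let $\xi$ be the vector bundle over $T$ whose fiber at $(\cdot,P)$ is $\im P\oplus T_PG$. It is a subbundle of a trivial bundle, and the orthogonal projection onto it is polynomial in $P$.

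For a small $\rho$, put
$$N=\{(x,v,P):\ x\in X,\ v\in\im\nu(x),\ P\in G,\ |v|^2+|P-\nu(x)|^2<\rho^2\}.$$
We regard $X$ as the subset $\{v=0,\ P=\nu(x)\}$, and we regard functions on $X$ as functions on $N$. Define
\begin{align*}
\pi(x,v,P)&=(\iota(x)+v,\ P)\in T,\\
s(x,v,P)&=\big(Pv,\ P\nu(x)(1-P)+(1-P)\nu(x)P\big).
\end{align*}
Then $s$ is a section of $\pi^*\xi$. Along $X$, its derivative in the fiber directions is $(\dot v,\dot P)\mapsto(\dot v,-\dot P)$. Only finitely many local situations occur. So we can fix $\rho$ such that
\begin{equation}\label{sbound}
4|s|^2\ge|v|^2+|P-\nu(x)|^2\quad\text{on }N,
\end{equation}
and such that $\pi$ is an open embedding on the part of $N$ over $\{\chi_i>1/2\}$, for every $i$.

The map $\pi$ has many sheets, which we separate using the indices. For each color $c$ put $\zeta^c=\sum_{c(i)=c}\chi_i\,\langle i\rangle$. Together these form a map $\zeta:X\to[-\pi/2,\pi/2]^r$ with $r=O(\log V)$. Let $E=T\times\T^r$, and write $z^c$ for the block of angles that belongs to the color $c$.

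\begin{lem}
The map $\Theta(p,w)=(\pi(p),\zeta(p)+w)$ is an open embedding of $N\times(-\frac13,\frac13)^r$ in $E$.
\end{lem}

\begin{proof}
It is a local diffeomorphism. Suppose that $\Theta(p,w)=\Theta(p',w')$, and that $p$ lies over $K_i$, with $c(i)=c$. Then $\zeta^c(p)=\langle i\rangle$, so $\zeta^c(p')$ is within $2/3$ of $\langle i\rangle$ in every coordinate. But $\zeta^c(p')$ is either $0$ or $\chi_j(p')\langle j\rangle$ for a single $j$. Hence $j=i$ and $\chi_i(p')>1/2$. Therefore $p=p'$ and $w=w'$.
\end{proof}

Choose two fixed cutoff functions $\kappa_1,\kappa_2$ of $|v|^2+|P-\nu(x)|^2$ with compact support in $N$. We require that $\kappa_2=1$ near $X$, and that $\kappa_1=1$ on the support of $\kappa_2$. In the same way choose $\gamma_1,\gamma_2:\T\to[0,1]$, supported in $(-\frac13,\frac13)$, with $\gamma_2=1$ near $0$ and $\gamma_1=1$ on the support of $\gamma_2$. Put $\Lambda_l=\kappa_l(p)\prod_j\gamma_l(w_j)$. Define a section $\sigma$ of the bundle $\Xi=\xi\oplus\R\oplus\R^r$ over $E$ by
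$$\sigma(\Theta(p,w))=\big(\Lambda_1s(p),\ \ 1+\Lambda_2\,(h(p)-1),\ \ \Lambda_1\sin w\big),$$
and by $\sigma=(0,1,0)$ outside the image of $\Theta$. The sine is applied to each coordinate.

At a point where $|\sigma|<1$ we have $\Lambda_2\ne0$, and hence $\Lambda_1=1$. If $|\sigma|$ is smaller than a suitable fixed constant, then \eqref{sbound} also gives $\Lambda_2=1$. So at such points
\begin{equation}\label{small}
\sigma=(s,h,\sin w).
\end{equation}
In particular, the zero set of $\sigma$ is $\Theta((M\sqcup Y)\times0)$.

\begin{lem}\label{sigmacheap}
The section $\sigma$ is cheap.
\end{lem}

\begin{proof}
Write $\sigma-(0,1,0)=\sum_i\sigma_i$, where $\sigma_i=\psi_i(p)(\sigma-(0,1,0))$, extended by zero. It suffices to treat the sum over the indices of one color $c$. Note that $\sigma_i$ vanishes unless $|z^c-\langle i\rangle|_\infty<1/3$.

Let $p_i(y)$ be the inverse of $\pi$ on the part of $N$ over $\{\chi_i>1/2\}$. Evaluate
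\begin{equation}\label{three}
\psi_i\kappa_1s,\qquad\psi_i\kappa_2(h-1),\qquad\psi_i\kappa_1
\end{equation}
at $p_i(y)$ and extend by zero. The resulting smooth functions on $T$ come from a finite list. On their supports, each $\chi_j(p_i(y))$ with $j\sim i$ agrees with a smooth function on $T$ taken from a finite list. Add the codes of all these functions, and the colors of the neighbors, to the record of $i$. Replace the record by the null record if $c(i)\ne c$. It is still a quick function of $i$.

Each coordinate of $\zeta(p_i(y))$ is a sum of $O(1)$ terms $\pm\frac\pi2\chi_j(p_i(y))$, where the sign is given by one letter of $j$. Put $w=z-\zeta(p_i(y))$. Then each of the functions \eqref{three}, $\gamma_l(w_j)$ and $\sin w_j$ is a fixed smooth function of $y$, of at most one angle, and of $O(1)$ letters of the record. Here we interpolate multilinearly in the letters, and we take the functions \eqref{three} to be zero for the null record. The components of $\sigma_i$ are products of these functions.

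In this formula for $\sigma_i$, substitute for the record the cheap function of $z^c$ given by Lemma \ref{cheap}(2). Then multiply by $\prod_j\beta_1(z^c_j)$, where $\beta_1:\T\to[0,1]$ equals $1$ within $1/3$ of $\pm\pi/2$ and vanishes at distance at least $2/5$ from these points. The result is cheap by Lemma \ref{cheap}(1). It equals $\sigma_i$ when $z^c$ is within $2/5$ of $\langle i\rangle$ for an index $i$ of color $c$, and it is zero elsewhere. So it is exactly $\sum_{c(i)=c}\sigma_i$.
\end{proof}

\subsection{Equations near $Y$}

The Gauss map of the nonsingular algebraic set $Y\times\R$ is regular \cite[\S3.4]{BCR}, and $Y$ is projectively closed. Hence $Y_0=\pi(Y)$ is a fixed nonsingular algebraic subset of $T$. Let $q=(q_1,q_2,\dots)$ be a finite set of generators of its ideal. Near $Y$ the map $\zeta$ is a constant $\zeta_0$. Define on all of $E$
$$\omega=z-\zeta_0,\qquad g_j=\frac{1+\cos\omega_j}2,\qquad Q=|q(y)|^2+1-\prod_jg_j .$$
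The polynomial $Q$ is cheap and nonnegative, and its zero set is $\Theta(Y\times0)$.

Fix a small $\delta\in(0,1/2)$. Then $\{Q\le\delta\}$ lies in the image under $\Theta$ of a small neighborhood of $Y\times0$, on which $w=\omega$ and \eqref{small} holds. There $(s,h)$ is a fixed function of $y$ that vanishes transversally on $Y_0$. The differentials of the $q_l$ span the conormal bundle of $Y_0$. So there are a fixed smooth matrix $\Gamma(y)$ and a fixed $c_0\in(0,1)$ such that
$$\sigma=(\Gamma q,\ \sin\omega),\qquad|\Gamma q|\ge2c_0|q|\qquad\text{on }\{Q\le\delta\}.$$
Approximate $\Gamma$ within $c_0$ by a fixed polynomial matrix $\tilde\Gamma$. Let $\sigma_T$ be the orthogonal projection of $\tilde\Gamma q$ to $\xi\oplus\R$, and put
$$\sigma_0=(\sigma_T(y),\ \sin\omega).$$
This is a cheap polynomial section of $\Xi$.

We have $4g_j(1-g_j)=\sin^2\omega_j$. On $\{Q\le\delta\}$ we also have $g_j\ge1/2$, and so
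$$Q\le|q|^2+\sum_j(1-g_j)\le|q|^2+|\sin\omega|^2 .$$
Consequently every convex combination $\sigma'$ of $\sigma$ and $\sigma_0$ satisfies
\begin{equation}\label{convex}
|\sigma'|\ge c_0\sqrt Q\ge c_0Q\qquad\text{on }\{Q\le\delta\}.
\end{equation}

The next lemma will let us discard $Y$ by adding one equation.

\begin{lem}\label{residual}
There are a polynomial $D$ and a polynomial vector $R$ on $E$, of cost $O(n)$, such that $DQ=R\cdot\sigma_0$, and such that $R=0$ and $D\ne0$ at every point of $\{Q=0\}$.
\end{lem}

\begin{proof}
Near $Y_0$ we have $|\sigma_T|\ge c_0|q|$. So at each point of $Y_0$, the components of $\sigma_T$ include $\operatorname{codim}Y_0$ functions with independent differentials. In the regular local ring of $T$ at that point, these generate a prime ideal. It is contained in the ideal of $Y_0$ and has the same height, so the two ideals coincide.

Consider the ideal of polynomials on $T$ whose products with all the $q_l$ lie in the ideal generated by the components of $\sigma_T$. By what we have just shown, it has no zero on $Y_0$. Let $D_0$ be the sum of the squares of a set of its generators. Then $D_0$ has no zero on $Y_0$, and
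$$D_0|q|^2=\sum_lq_l\,(D_0q_l)=R_0\cdot\sigma_T,$$
where $R_0$ is a fixed polynomial vector that vanishes on $Y_0$.

Next, let $D_1=\prod g_j$. Then
$$D_1(1-D_1)=D_1\sum_j(1-g_j)\prod_{l<j}g_l=R_1\cdot\sin\omega,\qquad
(R_1)_j=\frac{\sin\omega_j}4\prod_{l<j}g_l\prod_{l\ne j}g_l .$$
Take $D=D_0D_1$ and $R=(D_1R_0,\,D_0R_1)$. These need $O(r^2)$ gates.
\end{proof}

\subsection{Proof of Theorems D and A}

Let $\theta:\R\to[0,1]$ be a fixed smooth function, equal to $0$ near $0$ and to $1$ on $[\delta,\infty)$. By Lemmas \ref{cheap} and \ref{sigmacheap}, the section
$$F=\frac{\theta(Q)}Q\,(\sigma-\sigma_0)$$
is cheap. Approximate it by a polynomial map and project to $\Xi$. This gives a polynomial section $\tilde F$ of cost $O_A(n)$ with $\|F-\tilde F\|_1\le n^{-A}$. The constant $A$ will be chosen large, independently of the member. Put
$$\tilde\sigma=\sigma_0+Q\tilde F=(1-\theta(Q))\,\sigma_0+\theta(Q)\,\sigma+Q(\tilde F-F).$$
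This section vanishes on $\{Q=0\}$. By \eqref{convex}, it has no zero on $\{0<Q\le\delta\}$ once $2^{-A}<c_0$. On $\{Q\ge\delta\}$ it is within $n^{O(1)-A}$ of $\sigma$ in $C^1$. The same is true in the coordinates $(p,w)$, since the differential of $\Theta$ has norm $n^{O(1)}$.

For a small fixed $\eta$, consider the tube
$$|t|^2+|v|^2+|P-\nu|^2+|w|^2<\eta^2$$
around $\Theta((M\sqcup Y)\times0)$. Here $t$ is the collar coordinate, and all norms are Euclidean. The part of the tube around $Y$ lies in $\{Q<\delta\}$, and the part around $M$ lies in $\{Q>\delta\}$. By \eqref{sbound} and \eqref{small}, $|\sigma|$ has a fixed positive lower bound outside the tube. So for large $A$, all zeros of $\tilde\sigma$ with $Q\ne0$ lie in the tube around $M$.

This tube is fibered over $M$ by slices with coordinates $(t,v,P,w)$, and on it $\sigma=(s,t,\sin w)$. Trivialize $\Xi$ over a slice by orthogonal projection to the fiber at its center. Then $\sigma$ becomes a map between spaces of equal dimension that vanishes at the center. Its differential there has an inverse of norm $O(1)$, and the differential varies by $O(\eta)$ over the slice. These bounds are uniform for the following reason. The variables $w$ enter only through $\sin w$, and in the other variables only finitely many maps occur, on compact sets.

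Fix $\eta$ small and then $A$ large. By the inverse function theorem, $\tilde\sigma$ has exactly one zero in each slice, and this zero is nondegenerate. Hence
$$\tilde M=\{\tilde\sigma=0,\ Q\ne0\}$$
is the graph of a smooth section over $M$, and $\tilde\sigma$ vanishes transversally along it.

By Lemma \ref{residual},
$$Q\,(D+R\cdot\tilde F)=R\cdot\tilde\sigma .$$
So $D+R\cdot\tilde F$ vanishes on $\tilde M$. On $\{Q=0\}$ it equals $D$, which has no zero there. Therefore
$$\tilde M=\{\tilde\sigma=0,\ \ D+R\cdot\tilde F=0\}.$$
This is an algebraic subset of $E$, nonsingular by transversality, and its equations have cost $O(n)$. Adding the fixed equations of $T$ proves Theorem D.

Now apply Proposition \ref{transition}. An isomorphism of real algebraic sets carries $\tilde M$ diffeomorphically onto a smooth submanifold. This proves Theorem A. \qed

\begin{rem}
Theorem A also holds for linkages in $\R^d$, for each $d\ge2$. In Lemma \ref{linear}, join every $u_j$ by bars of length $\sqrt2$ to pins at the last $d-2$ standard basis vectors. This confines $u_j$ to $\T$, and constructions (i) and (ii) work in every dimension.
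\end{rem}

\section{Counting configuration spaces}\label{counting}

In this section $n\ge2$ is an arbitrary integer.

\begin{lem}\label{count}
Let $F_1,\dots,F_J$ be polynomials of degree at most $4$ in $(\lambda,x)\in\R^a\times\R^b$, where $a,b=O(n)$. Suppose that every $F_j(\lambda,\cdot)$ is nonnegative and proper. As $\lambda$ varies, the $J$-tuple of homotopy types of the zero sets of the $F_j(\lambda,\cdot)$ takes at most $(J2^n)^{O(n)}$ values.
\end{lem}

\begin{proof}
Put $G_j=F_j+\eta\sum x_l^4-\tau$. Let $\Delta_j(\lambda,\eta,\tau)$ be the discriminant of the quartic form obtained by homogenizing $G_j$ in $x$. It has degree at most $4(b+1)3^b$. For each $\lambda$ it is a nonzero polynomial in $(\eta,\tau)$, because the Fermat quartic is smooth.

By Warren's bound \cite{W}, the complement of a hypersurface of degree $d$ in $\R^{a+2}$ has $O(d)^{a+2}$ components. So the set $\{\eta>0,\ \prod\Delta_j\ne0\}$ has $(J2^n)^{O(n)}$ components. Over this set, the sets $\{G_j\le0\}$ are compact manifolds with boundary and are locally uniformly bounded. By Ehresmann's theorem, their diffeomorphism types are constant on each component.

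Now take any $\lambda$. All small $\tau>0$ are regular values of the $F_j(\lambda,\cdot)$, and $\{F_j\le\tau\}$ is then homotopy equivalent to $\{F_j=0\}$ \cite[\S9.3]{BCR}. If $\eta$ is small enough in terms of $\tau$, then $\{G_j\le0\}$ is diffeomorphic to $\{F_j\le\tau\}$. This holds on a nonempty open set of pairs $(\eta,\tau)$, and that set contains a point where $\prod\Delta_j\ne0$.
\end{proof}

\noindent{\em Proof of Theorem B and Corollary C.} Consider a linkage with at most $n$ bars. Delete its isolated vertices, and pin one vertex in each component that has no pin. This does not change the homotopy type of the configuration space. There are now $n^{O(n)}$ possible marked graphs. For each of them, the configuration space is the zero set of the proper quartic
\begin{equation}\label{quartic}
\sum_{[vw]}\big(|x_v-x_w|^2-\lambda_{vw}\big)^2+\sum_j|x_{w_j}-z_j|^2,
\end{equation}
which has $O(n)$ parameters. Each such zero set has $2^{O(n)}$ components \cite{Mi}. By Lemma \ref{count}, only $2^{O(n^2)}$ homotopy types of components occur.

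On the other hand, let $m\ge3$. For large $V$, the class $\cB(m,V)$ contains $2^{cV\log V}$ connected manifolds with different fundamental groups, where $c>0$ depends on $m$. We recall the argument from \cite{BGLM}. By \cite{GP,L} there is a closed nonarithmetic hyperbolic $3$-manifold whose group $\Gamma$ maps onto the free group of rank $2$. So $\Gamma$ has at least $k!$ subgroups of index $k$. By Mostow rigidity, isomorphic subgroups among these are conjugate in the commensurator of $\Gamma$. By the theorem of Margulis, the commensurator contains $\Gamma$ with finite index. So each isomorphism class contains $O(k)$ of our subgroups. Multiply the corresponding covers by a flat $(m-3)$-torus. The subgroup is recovered as the fundamental group modulo its center. After a rescaling independent of $k$, these manifolds lie in $\cB(m,O(k))$.

Comparing the two counts proves Theorem B. The first count is the upper bound in Corollary C. The second, together with Theorem A, gives the lower bound. \qed

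\section{How to draw Lipschitz curves}

In this section we prove Theorem E. For the upper bound it suffices to obtain the error $O(\eps)$.

Let $b=\lceil\log_2(1/\eps)\rceil$ and $V=2^b/b$. Then $n=O(\eps^{-1/2})$ and $b=O(\log V)$. For $0\le j<2^b$, round $\gamma(2\pi j/2^b)$ to a nearest point $\gamma_j$ of $2^{-b}\Z[i]$. The finitely many sequences $(\gamma_j)$ that arise will be the members of our family.

Each difference $\gamma_{j+1}-\gamma_j$ takes $O(1)$ values. Divide the indices into $O(V)$ blocks of length $2^{\lfloor\log_2b\rfloor}$. For each block, tabulate the first point and the differences; this takes $O(b)$ bits. One look-up and $O(b)$ additions then give the binary digits of $\gamma_j$, so these digits are a quick function of $j$. Apply Lemma \ref{memory}, and combine the output digits with their binary weights. We get a polynomial $F:[0,1]^b\to\C$ of cost $O(n)$. It is $O(1)$ on the cube, and it equals $\gamma_j+O(\eps)$ within $1/16$ of the vertex $j$.

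Suppose that $\theta\in[0,2\pi)$ and $\cos2^b\theta\le1/2$. The binary digits of $j=\lfloor2^b\theta/2\pi\rfloor$ are given by the signs of $\sin2^k\theta$ for $0\le k<b$, and these sines have absolute value at least $2^{-b-1}$. We have $S'\ge9/8$ on $[1/4,3/4]$. So $O(b)$ iterations of $S$ bring each $(1-\sin2^k\theta)/2$ within $1/16$ of the corresponding digit. The sines themselves are computed by repeated doubling of the angle. Substituting into $F$, we get a polynomial $P_1$ in $\cos\theta,\sin\theta$ of cost $O(n)$. It is $O(1)$ everywhere, and $P_1=\gamma+O(\eps)$ where $\cos2^b\theta\le1/2$.

The polynomial $P_2(\theta)=P_1(\theta+\pi2^{-b})$ has the same property where $\cos2^b\theta\ge-1/2$. Put $\varrho=S_p((1-\cos2^b\theta)/2)$, with $p$ a large constant. By \eqref{sharp},
$$\varrho P_1+(1-\varrho)P_2=\gamma+O(\eps)$$
on the whole circle. Apply Proposition \ref{transition} to this circuit, with no equations, taking for $x$ and $y$ the real and imaginary parts of the left-hand side. This proves the first assertion.

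For the converse, let $J=\lfloor1/(30\eps)\rfloor$ and $a_j=10\eps j+5\eps i$ for $1\le j\le J$. To each subset of $\{1,\dots,J\}$ associate a comb. It consists of the segment $[0,10\eps J]$ and the vertical segments from it to the points $a_j$ with $j$ in the subset. The comb is the image of an admissible $\gamma$. A set within Hausdorff distance $\eps$ of the comb meets the closed disk of radius $2\eps$ about $a_j$ exactly when $j$ belongs to the subset.

Suppose that every comb is drawn within $\eps$ by a vertex $P$ of a linkage with at most $N$ bars. The component of $P$ contains a pin, since $P$ stays bounded. We may pin the other components too. Join $P$ to a new pin at $a_j$ by a chain of two bars of length $\eps$. The new configuration space is nonempty exactly when $P$ can reach the $j$-th disk. Apply Lemma \ref{count} to the $J$ corresponding quartics \eqref{quartic}, for each of the $N^{O(N)}$ graphs. We get $2^J\le(J2^N)^{O(N)}$, and hence $N\ge c\,\eps^{-1/2}$. \qed

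\section{A brief history of the problem and the methods}\label{history}

Kempe \cite{Ke} showed how to trace arcs of algebraic curves, using chains of antiparallelograms to operate on angles. Complete universality theorems were proved by Kapovich and Millson \cite{KM}, King \cite{Ki}, and Jordan and Steiner \cite{JS}. They were extended to other geometries by Kourganoff \cite{Ko}, and to linkages without crossings by Abel et al.\ \cite{AD}.

As to size, Abbott \cite{A} proved that $O(d^2)$ bars suffice for a plane curve of degree $d$, and that this is optimal. Gallet et al.\ \cite{GK} draw bounded rational curves of degree $d$ with $O(d)$ links. Combined with trigonometric approximation, their result gives $O(1/\eps)$ links for a Lipschitz curve, where Theorem E gives $O(\eps^{-1/2})$. Singly exponential bounds on the number of homotopy types in general semialgebraic families are due to Basu and Vorobjov \cite{BV}. Lemma \ref{count} is a sharper count in a special case, in the spirit of \cite{W,GJ}.

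The storage of many bits in one real constant has a long history in the theory of analog circuits and neural networks. See Gashkov \cite{G}, Tur\'an and Vatan \cite{TV}, Bartlett, Maiorov and Meir \cite{BMM}, and Yarotsky \cite{Y}. Yarotsky and Zhevnerchuk \cite{YZ} read the bits with a polynomial dynamical system. For Lipschitz functions of one variable, this gives them every approximation rate strictly below the one used in Theorem E. Lemma \ref{memory} follows these ideas and Lupanov's device of splitting an address in two. What we needed in addition was a bound on the derivatives on the whole cube, with no logarithmic loss in size. The coding of a Lipschitz function by its increments goes back to Kolmogorov and Tikhomirov.

The reduction to finitely many local models is a standard device of quantitative topology; compare \cite{CDMW}. The use of the involution on $M\times M$ to construct cobordisms comes from the proof of Thom's theorem by Buoncristiano and Hacon \cite{BH}. The outline of \S\ref{realization}, which doubles a cobordism, approximates relative to its algebraic end and then removes that end, is Tognoli's \cite{T}.

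\end{document}
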